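\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\roman*), ref=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bCb}{\overline{\mathbf{C}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
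\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}

\title{On Weil's Bound for Representations of Non-Commutative Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bC$ be a curve in a linear algebraic group $\bG$ defined over $\Fq$ and let $\rho$ be a unitary representation of $\bG^F$. In this article we extend Weil's bound for character sums, with its exact constant, to the operator $\sum_{x\in\bC^F}\rho(x)$. The constant involves only the genus and the poles of the curve, (in particular it is independent of $\rho$ and of the dimension of $\bG$), and the result holds more generally for curves of automorphisms of a smooth affine variety. We give applications to the character values of finite linear groups, to groups generated by unipotent elements and to expansion in alternating groups.
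\end{abstract}

In what follows $q$ is a power of a prime $p$ and $k$ is an algebraic closure of $\Fq$. Varieties are taken over $k$ and, when they are defined over $\Fq$, the Frobenius endomorphism is written $F$. Such a variety is printed in bold and its set of rational points in roman, so that $V=\bV^F$. We fix a smooth connected affine curve $\bC$ defined over $\Fq$, with smooth completion $\bCb$ of genus $g$, and we set $\partial\bC=\bCb\setminus\bC$. Representations are complex, finite dimensional and unitary.

\section{Introduction}
Exponential sums run through the whole character theory of a finite reductive group $G$. They underlie Kawanaka's generalised Gelfand--Graev representations \cite{Kaw} and Lusztig's construction of unipotent supports \cite{Lus}, and the fourth roots of unity studied in \cite{Tay} are governed by Gauss sums. If $f$ is a class function and $\rho$ is irreducible then $\sum_x f(x)\rho(x)$ is a scalar, which one reads from the character table. If $f$ is the characteristic function of a subvariety then this sum is in general a large matrix, and the first thing one wants to know is its norm. For curves and one dimensional representations the answer is the following consequence of the Riemann hypothesis for curves, (see \cite{Wei}).

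\begin{thm}[Weil]\label{thm:weil}
Let $f\in\Fq[\bC]$ and $h\in\Fq[\bC]^\times$, and let $\psi$ and $\theta$ be characters of $\Fq$ and $\Fq^\times$. For $P\in\partial\bC$ let $a_P\geqslant0$ be the order of the pole of $f$ at $P$. If $\psi(f(x))\theta(h(x))$ is not constant on $C$ then
\[
\Big|\sum_{x\in C}\psi(f(x))\theta(h(x))\Big|\leqslant\Big(2g-2+\sum_{P\in\partial\bC}(1+a_P)\Big)\sqrt q .
\]
\end{thm}

\noindent For commutative algebraic groups this has grown into a general theory, (see \cite{FFK} and, for recent developments, \cite{Zur}). Much less is available when the group is not commutative. Bounds of the strength of Theorem~\ref{thm:weil} are known for special curves in $\GL_2$, by work of Katz \cite{Kat} and of Morgenstern \cite{Mor}, the latter depending on Drinfeld's proof of the Petersson conjecture \cite{Dri}. For a fixed algebraic group the Lang--Weil estimates lead to some power saving, (compare \cite{Tao}), but with constants depending on the group. In unbounded rank, spectral gaps have been obtained for particular generators using property (T), as in \cite{Kas1} and \cite{CK}.

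Our main result, Theorem~\ref{thm:A}, extends Theorem~\ref{thm:weil} to every linear algebraic group and every representation, with no loss in the constant. Here is the simplest case. Let $\gamma\in\GL_n(\Fq[x])$ be such that $\gamma(y)\gamma(x)^{-1}$ and $\gamma(x)^{-1}\gamma(y)$ have total degree at most $D$, where $D\geqslant 1$. Assume $\gamma(0)=1$ and let $G$ be the finite group generated by $\gamma(\Fq)$. Then
\begin{equation}\label{eq:simple}
\Big\|\sum_{x\in\Fq}\rho(\gamma(x))\Big\|\leqslant(D-1)\sqrt q
\end{equation}
for every non-trivial irreducible representation $\rho$ of $G$. There is no condition on $n$, on the characteristic or on the structure of $G$. The same inequality holds when $\gamma(x)$ is a non-linear polynomial automorphism, in which case $G$ may be an alternating group.

The proof uses neither $\ell$-adic cohomology nor automorphic forms. We build a surface containing two families of complete curves whose intersection matrix is the operator to be estimated, and we apply the Hodge index theorem. Several ideas are borrowed. The deduction of Weil's theorem from the index theorem on $\bCb\times\bCb$ is due to Mattuck--Tate \cite{MT} and Grothendieck \cite{Gro}. Our surface is a Lang covering in the manner of Deligne and Lusztig \cite{DL}, and the change of variables relating its two charts is their cyclic shift. Measuring ramification by blowing up along the diagonal is the method of Abbes and Saito \cite{AS}. Finally, Hecke operators arise as intersection matrices of supersingular cycles in work of Tian and Xiao \cite{TX}. What we believe to be new is that these ideas combine to give an inequality for arbitrary curves in arbitrary groups.

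The article is arranged as follows. Section~\ref{sec:cond} defines the constant in our bound and shows how to estimate it. The main result is stated and proved in Section~\ref{sec:main}, and Section~\ref{sec:sums} records what it says for linear groups. In Section~\ref{sec:char} we deduce that the bound $|\chi(s)|/\chi(1)=O(q^{-1/2})$, proved by Gluck \cite{Glu} for groups of Lie type, holds for every finite linear group generated by a polynomial curve of bounded degree. In Section~\ref{sec:unip} we treat groups generated by unipotent elements with small Jordan blocks, uniformly in the dimension. Lastly, Section~\ref{sec:alt} shows that four explicit polynomial maps of the plane make the groups $\Alt(p^2)$ into expanders.

\section{Conductors}\label{sec:cond}
Let $\bV$ be a smooth affine variety defined over $\Fq$. By a \emph{curve of automorphisms} of $\bV$ we mean an automorphism $\gamma$ of $\bC\times\bV$ which commutes with the projection to $\bC$ and is defined over $\Fq$. We write $\gamma(x)$ for the automorphism of $\bV$ attached to $x\in\bC$. For example, a morphism $\bC\to\GL_n$ defined over $\Fq$ is a curve of automorphisms of $\Aff^n$. We will work with the two morphisms $\bC\times\bC\times\bV\to\bV$ given by
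\[
\gamma^+(x,y)=\gamma(y)\gamma(x)^{-1}\qquad\text{and}\qquad\gamma^-(x,y)=\gamma(x)^{-1}\gamma(y).
\]
Both are the identity when $x=y$. Our constant measures how close $y$ must be to $x$ for them to remain bounded as $x$ approaches $\partial\bC$.

Fix $P\in\partial\bC$ and a uniformiser $t$ at $P$. Put $t_1=t(x)$ and $t_2=t(y)$, so that $t_2-t_1$ is a local equation for the diagonal $\Delta\subset\bCb\times\bCb$ at $(P,P)$. Given $m\geqslant1$ we blow up $m$ times, each time at the point above $(P,P)$ on the strict transform of $\Delta$. Let $\cO_{P,m}$ be the local ring of the resulting surface at the point above $(P,P)$ on the final strict transform. It is obtained from the local ring of $(P,P)$ by adjoining
\[
z=(t_2-t_1)/t_1^m
\]
and localising at the maximal ideal $(t_1,z)$. We have $\cO_{P,m}\subset\cO_{P,m+1}$, and $t_2/t_1=1+zt_1^{m-1}$ is a unit of $\cO_{P,m}$.

\begin{definition}\label{def:cond}
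The \emph{conductor} $m_P^{\pm}$ of $\gamma$ at $P$ is the least $m\geqslant1$ such that $f\circ\gamma^\pm\in\cO_{P,m}\otimes_k k[\bV]$ for all $f\in k[\bV]$. We then set
\[
d^\pm=\max\Big\{0,\;2g-2+\sum_{P\in\partial\bC}m_P^\pm\Big\}\qquad\text{and}\qquad d(\gamma)=\sqrt{d^+d^-}.
\]
\end{definition}

\noindent It is enough to check the condition for $f$ in a finite generating set of $k[\bV]$. Note also that the conductor of a product family $\gamma_1\times\gamma_2$, acting on $\bV_1\times\bV_2$, is the larger of the two conductors.

\begin{lem}\label{lem:cond}
The conductors $m_P^\pm$ are finite, and they satisfy the following bounds.
\begin{enumerate}
\item\label{it:poly} Assume $\bC=\Aff^1$. If $D\geqslant1$ and the functions $f\circ\gamma^\pm$ have total degree at most $D$ in $x$ and $y$, for $f$ in a generating set of $k[\bV]$, then $d(\gamma)\leqslant D-1$.
\item\label{it:lin} Assume $\gamma:\bC\to\GL_n$. If $t^a\gamma$ and $t^b\gamma^{-1}$ are regular at $P$, where $a,b\in\mathbb Z$, then $m_P^\pm\leqslant1+a+b$.
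\item\label{it:add} Assume $\gamma(x)$ is the translation of $\Aff^1$ by $f(x)$. If $f$ has a pole of order $a\geqslant 0$ at $P$ then $m_P^\pm\leqslant1+a$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand $f\circ\gamma^\pm-f$ in a basis of $k[\bV]$. The finitely many non-zero coefficients are regular on $\bC\times\bC$ and vanish on the diagonal. Hence each is of the form $(t_2-t_1)c/(t_1t_2)^N$ with $c$ regular at $(P,P)$, and this lies in $\cO_{P,m}$ once $m\geqslant2N$. This proves finiteness.

Now let $\varphi=t^{-a}\varphi_0$, with $\varphi_0$ regular at $P$. As $t_2-t_1$ divides $\varphi_0(y)-\varphi_0(x)$ we have
\begin{equation}\label{eq:diff}
\varphi(y)-\varphi(x)=t_1^{-a}\big((1+zt_1^{m-1})^{-a}\varphi_0(y)-\varphi_0(x)\big)\in t_1^{m-1-a}\cO_{P,m}.
\end{equation}
This gives \ref{it:add}. It also gives \ref{it:lin}, because $\gamma^\pm-1$ is the product, in one order or the other, of $\gamma(y)-\gamma(x)$ and $\gamma(x)^{-1}$. In case \ref{it:poly} we have $P=\infty$ and $f\circ\gamma^\pm-f=(y-x)Q$, with $Q$ of degree at most $D-1$ in $x$ and $y$. By \eqref{eq:diff} we have $y-x\in t_1^{m-2}\cO_{P,m}$, while the coefficients of $Q$ lie in $t_1^{1-D}\cO_{P,m}$. Therefore $m_\infty^\pm\leqslant D+1$ and $d^\pm\leqslant D-1$.
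\end{proof}

\begin{rem}
For $\gamma:\bC\to\GL_n$ the coefficient of $z$ in $\gamma^+$ is $t_1^m(d\gamma/dt)\gamma^{-1}$. Thus $m_P^+$ is at least the order of the pole of $d\gamma\cdot\gamma^{-1}$, and similarly $m_P^-$ is at least that of $\gamma^{-1}d\gamma$. One should think of $d^+$ and $d^-$ as the degrees of the right and left Gauss maps of the curve, corrected to allow for the higher divided powers.
\end{rem}

\section{The Main Result}\label{sec:main}
Let $\gamma$ be a curve of automorphisms of $\bV$ and let $R$ be a finite commutative $\Fq$-algebra. Each $x\in C$ gives a permutation $\gamma(x)$ of the finite set $\bV(R)$. We denote by $G$ the group generated by these permutations and by $H\leqslant G$ the subgroup generated by the elements $\gamma(x)^{-1}\gamma(y)$, for $x,y\in C$. If $\rho$ is a representation of $G$ on a space $M$ then we put
\[
A_\rho=\sum_{x\in C}\rho(\gamma(x)).
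\]
A vector $w\in M$ satisfies $\|A_\rho w\|=|C|\,\|w\|$ exactly when all the vectors $\rho(\gamma(x))w$ coincide, that is when $w\in M^H$. So there can be no cancellation on $M^H$, and this turns out to be the only obstruction.

\begin{thm}\label{thm:A}
For every $R$, every representation $\rho$ of $G$ and every vector $w$ orthogonal to $M^H$ we have
\[
\|A_\rho w\|\leqslant d(\gamma)\sqrt q\,\|w\|.
\]
Equivalently, each singular value of $A_\rho$ is either equal to $|C|$ or is at most $d(\gamma)\sqrt q$.
\end{thm}

\noindent The two formulations agree because $M^H$ is the eigenspace of $A_\rho^*A_\rho$ for the eigenvalue $|C|^2$. All the geometry needed for the proof is contained in the next statement, in which we write
\[
\alpha=2g-2+\sum_Pm_P^+\qquad\text{and}\qquad\beta=q\Big(2g-2+\sum_Pm_P^-\Big).
\]

\begin{prop}\label{prop:A}
There exists a smooth quasi-projective surface $\bS$ over $k$, (possibly disconnected), containing complete irreducible curves $D_v$ and $E_v$, for $v\in V$, such that
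\[
D_v\cdot D_{v'}=-\alpha\,\delta_{v,v'},\qquad E_v\cdot E_{v'}=-\beta\,\delta_{v,v'},\qquad D_v\cdot E_{v'}=|\{x\in C\mid v=\gamma(x)v'\}|.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:A}, assuming Proposition~\ref{prop:A}]
We may assume $C$ is not empty. Let us first take $R=\Fq$ and $\rho$ the permutation representation on $V$. Then $A_\rho$ is the matrix $(D_v\cdot E_{v'})$. It defines a bipartite multigraph on two copies of $V$ which is regular of degree $|C|$, and it is the direct sum of the square matrices attached to the connected components of this graph. Let $A_0$ be one of these matrices. Its largest singular value is $|C|$.

The curves labelled by the vertices of our component have a connected union, so they lie in one connected component $\bS_0$ of $\bS$. By resolution of singularities for surfaces \cite{Lip} we may embed $\bS_0$ as an open subset of a smooth connected projective surface. This does not affect the intersection numbers of complete curves contained in $\bS_0$. The Hodge index theorem \cite[V.1.9]{Har} states that the intersection form on such a surface has exactly one positive eigenvalue. Consequently the Gram matrix
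\[
\begin{pmatrix}-\alpha I&A_0\\ A_0^{\mathsf T}&-\beta I\end{pmatrix}
\]
has at most one positive eigenvalue, counted with multiplicity. This remains true if we replace $\alpha$ and $\beta$ by any real numbers $\alpha'>d^+$ and $\beta'>qd^-$, since we are then subtracting a positive definite matrix. The new matrix is congruent to
\[
\begin{pmatrix}-I&A_0/\sqrt{\alpha'\beta'}\\ A_0^{\mathsf T}/\sqrt{\alpha'\beta'}&-I\end{pmatrix},
\]
whose eigenvalues are $-1\pm\sigma/\sqrt{\alpha'\beta'}$ with $\sigma$ running over the singular values of $A_0$. Hence only the largest singular value can exceed $\sqrt{\alpha'\beta'}$. Letting $\alpha'\to d^+$ and $\beta'\to qd^-$ proves the theorem for this representation.

In general let $N=|\bV(R)|$ and let $\bV'$ be the product of $N$ copies of the Weil restriction of $\bV_R$ from $R$ to $\Fq$. This is a smooth affine variety with $\bV'(B)=\bV(B\otimes_{\Fq}R)^N$ for every $\Fq$-algebra $B$. Any family of endomorphisms of $\bV$ induces one of $\bV'$ over the same base. So $\gamma$ induces a curve of automorphisms $\gamma'$ of $\bV'$ and, taking the base to be $\operatorname{Spec}\cO_{P,m}$, we see that $d(\gamma')\leqslant d(\gamma)$. An enumeration of $\bV(R)$ is a point of $V'$ with trivial stabiliser in $G$. Thus the permutation representation on $V'$ contains the regular representation of $G$, hence every irreducible representation, and we conclude by the first case applied to $\gamma'$.
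\end{proof}

It remains to construct the surface.

\begin{proof}[Proof of Proposition~\ref{prop:A}]
We proceed in three steps.

\smallskip\noindent\emph{The base.} Let $\Phi=\{(x,F(x))\}\subset\bCb\times\bCb$ be the graph of $F$. It is the pull-back of $\Delta$ under the morphism $F\times1$, which has degree $q$, so $\Delta^2=2-2g$ and $\Phi^2=q(2-2g)$. The two curves meet transversally at the points $(x,x)$ with $x\in\bCb^F$. For each $P\in\partial\bC$ we perform
\begin{itemize}
\item $m_P^+$ successive blow-ups above $(P,P)$, with centres on the strict transforms of $\Delta$, and
\item $qm_{F(P)}^-$ successive blow-ups above $(P,F(P))$, with centres on the strict transforms of $\Phi$.
\end{itemize}
If $F(P)=P$ then both sequences begin with the same blow-up, which we perform once. It separates $\Delta$ from $\Phi$, so the remaining centres are distinct. Let $\bY$ be the surface obtained and let $\Delta'$ and $\Phi'$ be the strict transforms. Then
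\[
\Delta'^2=-\alpha,\qquad\Phi'^2=-\beta,
\]
and $\Delta'$ and $\Phi'$ meet transversally, precisely at the points $(x,x)$ with $x\in C$.

We regard $\bC\times\bC$ as an open subset of $\bY$ and call its complement the boundary. By Definition~\ref{def:cond} the family $\gamma^+$ extends to a morphism $\bW_1\times\bV\to\bV$, where $\bW_1\subset\bY$ is an open set containing $\bC\times\bC$ and $\Delta'$. We claim that the family $\eta(x,y)=\gamma^-(F(x),y)$ extends in the same way to an open set $\bW_2$ containing $\bC\times\bC$ and $\Phi'$. Let $s$ and $t$ be uniformisers at $P$ and $F(P)$, and put $m=m^-_{F(P)}$. The local ring of $\bY$ at the point of $\Phi'$ above $(P,F(P))$ has regular parameters
\[
s(x)\qquad\text{and}\qquad\big(t(y)-t(F(x))\big)/s(x)^{qm}.
\]
Now $t(F(x))$ is a unit multiple of $s(x)^q$. Hence pulling back by $F\times1$ sends the parameters $t_1$ and $z$ of $\cO_{F(P),m}$ into the maximal ideal of this local ring, and so maps $\cO_{F(P),m}$ into it. This proves the claim.

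Above each $P$ the curve $\Delta'$ meets just one component of the boundary, namely the last exceptional curve of its sequence. The same is true of $\Phi'$, because $\Phi$ has contact of order $q$ with $\bCb\times\{F(P)\}$ and we have blown up at least $q$ times. These two sets of components are disjoint, since the sequence for $\Phi$ has length at least $2$. Deleting from $\bW_1$ the components that miss $\Delta'$, and from $\bW_2$ those that miss $\Phi'$, we may therefore assume
\[
\bW_1\cap\bW_2=\bC\times\bC.
\]

\smallskip\noindent\emph{The covering.} Consider the closed subschemes
\[
\bT_1=\{(w,v)\in\bW_1\times\bV\mid F(v)=\gamma^+(w)v\},\qquad
\bT_2=\{(w,v')\in\bW_2\times\bV\mid F(v')=\eta(w)v'\}.
\]
Over a point $w=(x,y)$ of $\bC\times\bC$ make the substitution $v=\gamma(x)v'$. As $\gamma$ is defined over $\Fq$ we have $F(v)=\gamma(F(x))F(v')$. The equation of $\bT_1$ then reads $\gamma(F(x))F(v')=\gamma(y)v'$, which is the equation of $\bT_2$. So the two schemes glue to a scheme $\bT$, which is affine and of finite type over $\bW_1\cup\bW_2$.

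The variety $\bV$ is smooth and the differential of $F$ is zero. By the Jacobian criterion, $\bT_1$ is \'etale over $\bY$ at $(w,v)$ whenever the differential of $\gamma^+(w)$ at $v$ is invertible, and likewise for $\bT_2$. This covers all points above $\Delta'$, where $\gamma^+$ is the identity, and all points above $\Phi'$, where $\eta$ is the identity. Let $\bS\subset\bT$ be the open set on which $\bT\to\bY$ is \'etale. It is a smooth surface, and it is quasi-projective because it is quasi-finite and separated over $\bY$.

\smallskip\noindent\emph{The curves.} Above $\Delta'$ the equation of $\bT_1$ is $F(v)=v$. The preimage of $\Delta'$ in $\bS$ is therefore the disjoint union of the complete curves $D_v=\Delta'\times\{v\}$, for $v\in V$. Similarly the preimage of $\Phi'$ is the disjoint union of the complete curves $E_{v'}=\Phi'\times\{v'\}\subset\bT_2$, for $v'\in V$. An \'etale morphism preserves normal bundles and transversality. Hence $D_v^2=-\alpha$ and $E_{v'}^2=-\beta$, and all intersections between the two families are transverse and lie above points $(x,x)$ with $x\in C$. By the gluing rule, $D_v$ meets $E_{v'}$ above $(x,x)$ if and only if $v=\gamma(x)v'$.
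\end{proof}

\section{Exponential Sums in Linear Groups}\label{sec:sums}
Let $\bG\leqslant\GL_n$ be a closed subgroup and $\gamma:\bC\to\bG$ a morphism, both defined over $\Fq$. The group $\bG^F$ acts faithfully on $\Fq^n$, so Theorem~\ref{thm:A} applies to all of its representations. Together with Lemma~\ref{lem:cond}\ref{it:poly} this proves \eqref{eq:simple}. We may also twist by characters.

\begin{cor}\label{cor:twist}
Let $f$, $h$, $\psi$, $\theta$ and $a_P$ be as in Theorem~\ref{thm:weil} and set
\[
d_f^\pm=\max\Big\{0,\;2g-2+\sum_{P\in\partial\bC}\max\{m_P^\pm,1+a_P\}\Big\}.
\]
If $\rho$ is a representation of $\bG^F$ with no $H$-stable line then
\[
\Big\|\sum_{x\in C}\psi(f(x))\theta(h(x))\rho(\gamma(x))\Big\|\leqslant\sqrt{d_f^+d_f^-\,q}.
\]
\end{cor}

\begin{proof}
Let $x\in\bC$ act on $\Aff^n\times\Aff^1\times\Aff^1$ by $\gamma(x)$, translation by $f(x)$ and multiplication by $h(x)$. By Lemma~\ref{lem:cond} the last two families have conductors at most $1+a_P$ and $1$. Now apply Theorem~\ref{thm:A} to $\rho\otimes\psi\otimes\theta$. A non-zero vector fixed by the relevant subgroup would span an $H$-stable line in $\rho$.
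\end{proof}

\noindent With $\bG$ trivial the same argument gives back Theorem~\ref{thm:weil}. If $H=\bG^F$ is a perfect finite reductive group then the corollary covers every non-trivial irreducible representation, and so every generalised Gelfand--Graev representation $\Gamma_u$ with $u\neq1$. The bound depends on neither the rank of $\bG$ nor the class of $u$.

Independence of the dimension has a further consequence. Let $\mathcal R$ be any $\Fq$-algebra, possibly infinite and non-commutative, and let $\gamma\in\GL_n(\mathcal R[x])$ satisfy the hypotheses of \eqref{eq:simple}. Then \eqref{eq:simple} holds, with the same $D$, for the image of $\langle\gamma(\Fq)\rangle$ modulo every two-sided ideal of finite codimension. When $D-1<\sqrt q$ these congruence quotients therefore form a family of expanders, with an explicit gap.

The next example shows that our constant is the right one in a genuinely non-commutative case.

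\begin{exmp}
Assume $q$ is odd and $\varepsilon\in\Fq$ is not a square. Let $\bC$ be the conic $a^2-\varepsilon b^2=1$, which has $q+1$ rational points and two points at infinity. Let $R$ be a finite commutative $\Fq$-algebra and choose $\tau\in R$ with $1-\tau^2$ invertible. We define a curve in $\GL_2(R)$, (viewed as a group of $\Fq$-linear maps), by
\[
\gamma=1+\tau\xi,\qquad\xi=\begin{pmatrix}a&-\varepsilon b\\ b&-a\end{pmatrix}.
\]
As $\xi^2=1$ we have $\gamma^{-1}=(1-\tau\xi)/(1-\tau^2)$. Over $k$ we may conjugate $\xi$, by a constant matrix, to the antidiagonal matrix with entries $t$ and $t^{-1}$, where $t=a+b\sqrt\varepsilon$. Each entry of $\gamma^\pm$ is then a linear combination of $1$, $t_2-t_1$, $t_2^{-1}-t_1^{-1}$, $t_1/t_2$ and $t_2/t_1$. By \eqref{eq:diff} all conductors are at most $2$, so $d(\gamma)\leqslant2$. Hence every component of the associated $(q+1)$-regular bipartite graph has its non-trivial eigenvalues in $[-2\sqrt q,2\sqrt q]$. These are essentially the Ramanujan graphs of Morgenstern \cite{Mor}, so the conclusion is known, but this proof does not use Drinfeld's theorem. By the Alon--Boppana theorem, (see \cite{Lub}), the constant $2$ cannot be lowered.
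\end{exmp}

\section{Character Values}\label{sec:char}
We now show that Theorem~\ref{thm:A} controls individual character values. The argument plays two applications of the theorem against each other, one in the representation itself and one in its endomorphism algebra.

\begin{thm}\label{thm:char}
Let $h\in\GL_n(\Fq[x])$ satisfy $h(0)=1$ and $\deg h+\deg h^{-1}\leqslant e$, where $e\geqslant1$, and let $G$ be the group generated by $h(\Fq)$. Assume $q>25e^2$. Then for all $\chi\in\Irr(G)$ and $s\in G$ we have either $|\chi(s)|=\chi(1)$ or
\[
\frac{|\chi(s)|}{\chi(1)}\leqslant\frac{3e}{\sqrt q}.
\]
\end{thm}

\begin{proof}
Let $\rho$ afford $\chi$ on the space $M$. Put $\phi=\chi/\chi(1)$ and $\lambda=e/\sqrt q<1/5$. We give $\End(M)$ the Hilbert--Schmidt norm $\|\cdot\|_2$, normalised so that the identity has norm $1$. Fix $s\in G$ and consider
\[
B=\frac1q\sum_{x\in\Fq}\rho\big(h(x)sh(x)^{-1}\big).
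\]
By Schur's lemma $G$ fixes no non-zero endomorphism of trace zero under conjugation. Applying Theorem~\ref{thm:A} to the curve $h$, for which $d(h)\leqslant e$, and to the vector $\rho(s)-\phi(s)I$ we obtain
\begin{equation}\label{eq:hs}
\|B-\phi(s)I\|_2\leqslant\lambda\sqrt{1-|\phi(s)|^2}.
\end{equation}
On the other hand the curve $hsh^{-1}$ and its inverse have degree at most $e$. So $d(hsh^{-1})\leqslant2e$, and by Theorem~\ref{thm:A} each singular value of $B$ is either $1$ or at most $2\lambda$.

Take an orthonormal basis of eigenvectors for $B^*B$. By \eqref{eq:hs} some member $w$ of this basis satisfies $\|Bw-\phi(s)w\|\leqslant\lambda\sqrt{1-|\phi(s)|^2}$. The number $\|Bw\|$ is a singular value of $B$, so according to its size we get
\begin{equation}\label{eq:gap}
|\phi(s)|\leqslant3\lambda\qquad\text{or}\qquad|\phi(s)|\geqslant1-2\lambda^2.
\end{equation}

Let $N$ be the set of $s\in G$ satisfying the second inequality. We must show that $N$ acts by scalars. The function
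\[
\delta(s)=\min_{|\zeta|=1}\|\rho(s)-\zeta I\|_2=\sqrt{2-2|\phi(s)|}
\]
satisfies $\delta(ss')\leqslant\delta(s)+\delta(s')$ and is at most $2\lambda$ on $N$. Thus for $s,s'\in N$ we have $|\phi(ss')|\geqslant1-8\lambda^2>3\lambda$, and \eqref{eq:gap} forces $ss'\in N$. It follows that $N$ is a normal subgroup. By Clifford theory the restriction of $\chi$ to $N$ is a multiple of $\theta_1+\cdots+\theta_r$, where the $\theta_i$ are distinct conjugate irreducible characters. Therefore
\[
\frac1{r\,\theta_1(1)^2}=\frac1{|N|}\sum_{s\in N}|\phi(s)|^2\geqslant(1-2\lambda^2)^2>\frac12,
\]
which gives $r=\theta_1(1)=1$ as required.
\end{proof}

\begin{rem}
The exponent of $q$ is optimal, as one sees from the values of the Weil characters of $\SL_2(q)$ at unipotent elements. For groups of Lie type a bound of this order is due to Gluck \cite{Glu}, and much sharper bounds are known for many classes \cite{BLST}. The point of Theorem~\ref{thm:char} is that it requires no structure theory. It applies equally to $p$-groups and to groups over finite rings, with a constant that is independent of $n$.
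\end{rem}

\section{Groups Generated by Unipotent Elements}\label{sec:unip}
To use the preceding results for a given group one needs a generating curve of small degree. For unipotent generators such a curve can be found by interpolation.

\begin{thm}\label{thm:unip}
Let $u_1,\dots,u_m:\mathbb G_a\to\GL_n$ be homomorphisms defined over $\Fq$ whose entries have degree at most $r$, where $r\geqslant1$. Assume the group $G=\langle u_1(1),\dots,u_m(1)\rangle$ contains each $u_i(\Fq)$ and that $q>100m^4r^2$. Then the following hold.
\begin{enumerate}
\item\label{it:ratio} If $\chi\in\Irr(G)$ and $|\chi(s)|\neq\chi(1)$ then $|\chi(s)|/\chi(1)\leqslant6m^2r/\sqrt q$.
\item\label{it:kaz} If $\rho$ is a representation of $G$ without non-zero fixed vectors, and $w$ is a unit vector, then $\|\rho(u_i(c))w-w\|\geqslant4/(5m)$ for some $i$ and some $c\in\Fq$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose distinct elements $a_0=0,a_1,\dots,a_m$ of $\Fq$. For $1\leqslant i\leqslant m$ let $\ell_i$ be the polynomial of degree $m$ with $\ell_i(a_j)=\delta_{i,j}$ for $0\leqslant j\leqslant m$, and put
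\begin{equation}\label{eq:interp}
h(x)=u_1(\ell_1(x))\cdots u_m(\ell_m(x)).
\end{equation}
Then $h(0)=1$ and $h(a_i)=u_i(1)$, so $h(\Fq)$ generates $G$. Both $h$ and $h^{-1}$ have degree at most $m^2r$, so \ref{it:ratio} is Theorem~\ref{thm:char} with $e=2m^2r$. By \eqref{eq:simple} the average of the vectors $\rho(h(x))w$ has norm less than $1/5$. Hence some $h(x)$ moves $w$ by at least $4/5$, and one of its $m$ factors moves $w$ by at least $4/(5m)$.
\end{proof}

Over the prime field the hypotheses amount to a condition on Jordan blocks.

\begin{cor}\label{cor:jordan}
Let $G\leqslant\GL_n(\Fp)$ be any group generated by $m$ unipotent elements whose Jordan blocks have size at most $r+1$, where $r\geqslant1$. If $p>100m^4r^2$ then the Kazhdan constant of $G$ for these generators is at least $1/(mp)$, and the characters of $G$ satisfy Theorem~\ref{thm:unip}\ref{it:ratio}. In particular, for fixed $p$, $m$ and $r$ the Cayley graphs of all such groups, in all dimensions $n$, are uniform expanders.
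\end{cor}

\begin{proof}
If $(u-1)^{r+1}=0$ then $u(x)=\sum_{j\leqslant r}\binom xj(u-1)^j$ is a homomorphism of degree at most $r$ with $u(\Fp)=\langle u\rangle$, (here we use $r<p$). So Theorem~\ref{thm:unip} applies. Each $u(c)$ is a product of at most $p/2$ copies of $u$ or of $u^{-1}$, hence some generator moves $w$ by at least $8/(5mp)$.
\end{proof}

\noindent This should be compared with \cite{Kas1}, where the groups $\SL_n(p)$ are shown to be expanders for specially constructed generators. Here the generators are arbitrary subject to the stated condition, and nothing is assumed about the group they generate.

\section{The Alternating Groups}\label{sec:alt}
So far we have only used linear automorphisms. Let us now take $q=p\geqslant5$ and $\bV=\Aff^2$, and consider the one-parameter groups
\begin{align*}
u_1(x)(a,b)&=(a+x,b),& u_2(x)(a,b)&=(a+xb,b),\\
u_3(x)(a,b)&=(a,b+xa^2),& u_4(x)(a,b)&=(a,b+xa).
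\end{align*}
We abbreviate $u_i(1)$ to $u_i$, and we define $h$ by \eqref{eq:interp} with $m=3$.

\begin{thm}\label{thm:alt}
The permutations $h(x)$ of $\Fp^2$, for $x\in\Fp$, generate $\Alt(p^2)$, and every non-trivial irreducible representation $\rho$ of this group satisfies
\[
\Big\|\sum_{x\in\Fp}\rho(h(x))\Big\|\leqslant23\sqrt p.
\]
Furthermore the Cayley graphs of the groups $\Alt(p^2)$ with respect to $\{u_1,u_2,u_3,u_4\}$ form a family of expanders.
\end{thm}

\begin{proof}
The group generated by $h(\Fp)$ is $G=\langle u_1,u_2,u_3\rangle$, and $H=G$ because $h(0)=1$. Conjugating $u_3$ by $u_1$ shows that $G$ contains $(a,b)\mapsto(a,b+2a+1)$. Conjugating again we find that it contains $(a,b)\mapsto(a,b+2)$, and so $u_4$. Hence $G\geqslant\ASL_2(p)$. By a theorem of Mortimer \cite{Mort}, a permutation group on $\Fp^2$ containing $\ASL_2(p)$ either consists of affine maps or contains the alternating group. Since $u_3$ is not affine and the generators have odd order, we get $G=\Alt(p^2)$.

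The maps $h(x)$ and $h(x)^{-1}$ have degree at most $2$ in $(a,b)$, and degree at most $6$ and $9$ respectively in $x$. So $h(y)h(x)^{-1}$ has total degree at most $6+2\cdot9$ in $x$ and $y$, while $h(x)^{-1}h(y)$ has total degree at most $9+2\cdot6$. Thus $d(h)\leqslant23$ by Lemma~\ref{lem:cond}\ref{it:poly}, and the inequality follows from Theorem~\ref{thm:A}.

For the last statement we may discard finitely many primes and assume $p>46^2$. Let $w$ be a unit vector, in a representation without non-zero fixed vectors, which is moved by at most $\epsilon$ by each of $u_1,\dots,u_4$. Over $\mathbb Z$ the maps $u_1$, $u_2$ and $u_4$ generate $\ASL_2(\mathbb Z)$. The pair $(\ASL_2(\mathbb Z),\mathbb Z^2)$ has relative property (T) \cite[\S4.2]{BHV}, and the groups $\SL_2(p)$ are expanders for the elementary matrices by Selberg's theorem, (see \cite{Lub}). Together these give an absolute constant $\kappa\geqslant1$ such that each element of $\ASL_2(p)$ moves $w$ by at most $\kappa\epsilon$.

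For $c\neq0$, conjugating $u_3$ by $(a,b)\mapsto(ca,c^{-1}b)$ gives $u_3(c^3)$. By the Cauchy--Davenport theorem every element of $\Fp$ is a sum of three cubes. Hence each $u_3(x)$ moves $w$ by at most $9\kappa\epsilon$, and each $h(x)$ moves it by at most $10\kappa\epsilon$. But the average of the vectors $\rho(h(x))w$ has norm less than $1/2$, so $\epsilon\geqslant1/(20\kappa)$.
\end{proof}

\begin{rem}
Expanding generators for the alternating groups were first found by Kassabov \cite{Kas2}. Caprace and Kassabov \cite{CK} obtain such generators from polynomial automorphisms in three or more variables, by establishing property (T). That approach does not carry over to the plane, whose automorphism group is an amalgamated product.
\end{rem}

It is natural to ask for the analogue of Theorem~\ref{thm:A} when $\bC$ is replaced by a variety of dimension $n>1$, and we have not obtained one. The Lang covering still makes sense, and it contains two families of $n$-dimensional subvarieties inside a variety of dimension $2n$. However, quite apart from the work needed at the boundary, the inequality that would replace the index theorem is an instance of Grothendieck's standard conjecture of Hodge type, which is open in positive characteristic.

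\end{document}
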